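# Cops and robber on string graphs: sublinear in the genus, and between 6 and 12 in the plane

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *string graph* on a closed surface S is the intersection graph of finitely many curves in S. Let mc(S) be the largest cop number of a connected string graph on S. Write γ for the Euler genus of S, so γ = 2g if S is orientable of genus g.

**Previous results.** Gavenčiak, Gordinowicz, Jelínek, Klavík and Kratochvíl [10] proved 3 ≤ mc ≤ 15 in the plane. Das and Gahlawat [6] lowered the upper bound to 13. Durocher, Kryven and Löffler [7] raised the lower bound to 4.

On other surfaces, the best upper bounds I know are 10g+15 and 10γ+15, from [10]. Even for graphs embedded without crossings, the known upper bounds are linear. The best general one is 4g/3+10/3 [3] (see also [11]), and about 1.27g for large g was announced in [9]. Schroeder [16] conjectured g+3. The best lower bound is g^{1/2−o(1)}, which comes from embedded graphs [12].

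**New results.** We improve both sides of parts (iii), (iv) and (v) of the main theorem of [10].

**Theorem A.** As γ → ∞, mc(S) = O(γ / log log γ).

**Theorem B.** In the plane, 6 ≤ mc ≤ 12.

**Theorem C.** Every surface satisfies mc(S) ≤ 8γ+12, and every orientable surface satisfies mc(S) ≤ 8g+12. If S is not the Klein bottle, then mc(S) ≥ ⌊(7+√(1+24γ))/2⌋.

Every graph embedded in S is a string graph on S. So Theorem A has the following consequence, which to my knowledge is also new.

**Corollary.** Connected graphs of genus g have cop number O(g / log log g). In particular, Schroeder's conjecture holds for all sufficiently large g.

The exact value in the plane and the true order of growth in γ remain open. The bounds of [10] for outer-string graphs are not improved here.

Sections 2 and 3 prove Theorems B and C. Sections 4–8 prove Theorem A. Section 7 adapts the entropy argument in Erde's proof of the weak Meyniel conjecture [8], and proves the version we need. Standard facts about surfaces can be found in [13].

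## 2. Lower bounds

The following construction forces the cops to surround the robber, in the spirit of the game in [4].

**Lemma 1.** If a connected graph Γ of minimum degree δ ≥ 1 embeds in S, then mc(S) ≥ δ+1.

*Proof.* Let Q be the binary vector space with a block of 2δ+1 coordinates for each edge of Γ. Define G on V(Γ)×Q as follows.

- Each set {v}×Q is a clique.
- For uv ∈ E(Γ), join (u,x) to (v,y) when x+y is a unit vector of the block uv.

To represent G, choose closed discs D_v ⊂ S with disjoint interiors, such that D_u∩D_v is an arc if uv ∈ E(Γ) and is empty otherwise. Give each edge of G between the cliques of u and v its own point on that arc. Represent (v,x) by the union of the radii of D_v leading to the points of its edges. These stars can be traced by curves, and their intersection graph is G.

Against δ cops, the robber always moves to a vertex that no cop occupies or is adjacent to. A clique with no cop contains such a vertex, since each cop has at most 2δ+1 neighbours in it and |Q| > δ(2δ+1). This gives him a starting vertex.

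Now suppose he is at (v,x) and the cops have moved. For some u in the closed neighbourhood of v, the clique of u contains no cop. If u = v, he moves within his clique. Otherwise consider his 2δ+1 neighbours (u, x+e_i).

A cop at (w,y) is adjacent to (u, x+e_i) only if x+y = e_i+e_j for some j in the block uw. If i = j, then (w,y) = (v,x), which is excluded. So i belongs to the two-element support of x+y. Each cop therefore rules out at most two of these neighbours, and one remains. ∎

The icosahedron gives the lower bound in Theorem B. By the Ringel–Youngs theorem [15], K_n with n = ⌊(7+√(1+24γ))/2⌋ embeds in S unless S is the Klein bottle. This gives the lower bound in Theorem C.

## 3. Fences, and twelve cops

Let G be a connected string graph on S. As usual, we may take the curves to be piecewise linear. Their union is then a finite graph H embedded in S. Each v ∈ V(G) corresponds to a connected subgraph R_v of H, its *region*. Two vertices of G are adjacent exactly when their regions share a vertex. We identify subsets of V(H) with the subgraphs they induce.

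The robber is *in* U ⊆ V(H) if his region is contained in U. He *touches* a set if his region meets it after one of his moves, where passing counts as a move.

Let c(U) be the least number of cops who, starting anywhere and moving in all of G, can capture every robber who stays in U. The function c is monotone, and c(U) is the maximum of c over the components of U. The cop number of G is at most c(V(H)).

Fix a connected set U. A *piece* is a component of a region restricted to U. Let d be the distance in the graph on U that joins two vertices when they lie in a common piece. Write B(Y,r) for the set of vertices within distance r of Y.

A cop is *at* x if his region contains x. He can get from x to y in d(x,y) moves. Vertices touched i moves apart by a robber in U have distance at most i+1.

A *fence of length ℓ* is a path P in U, together with a base point a ∈ U and pieces X_j indexed by an interval I of ℓ+1 integers, such that:

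- each X_j meets P, and consecutive pieces intersect;
- every x ∈ P satisfies d(a,x) ∈ I and x ∈ X_{d(a,x)}.

Such a path has diameter at most ℓ+1.

In [10], five cops guard the whole neighbourhood of a shortest path. Guarding only a well-chosen curve saves one cop.

**Lemma 2.**

(a) Any a, b ∈ U are joined by a fence with base a and length d(a,b), along which d(a,·) is nondecreasing. Its subpaths are fences too.

(b) Four cops starting at vertices of a fence P of length ℓ can *guard* it after 2ℓ+3 moves. This means the following, as long as the robber has stayed in U. If he moves from v to w, and R_w contains a path inside U from R_v to P, then he is captured.

*Proof.* Call d(a,x) the level of x. Levels within a piece differ by at most one.

(a) Start at b. From a vertex of level j ≥ 1, choose a piece X_j containing it and a vertex of level j−1. Follow a path in X_j up to the first vertex of level j−1, and repeat. Finally let X_0 be any piece containing a. For a subpath, restrict I to the levels that occur on it.

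(b) In *formation i*, the cops occupy the regions of X_{i−1}, X_i, X_{i+1}, X_{i+2}. An index outside I is replaced by the nearest index in I.

Let φ be the least level in the robber's region, and let φ′ be the element of I nearest to φ. These change by at most one per move. The cops reach formation min I − 2 within ℓ+1 moves. They then step towards formation φ′, reach it within ℓ+2 further moves, and maintain it.

A piece of R_w meeting R_v has all its levels in [φ−1, φ+2]. If it contains x ∈ P, then a cop occupies the region of X_{d(a,x)}, and that cop captures the robber. ∎

In particular, a robber who stays in U cannot touch a guarded fence. The next lemma follows the scheme of Aigner and Fromme [1].

**Lemma 3.** If U_0 is planar, then c(U_0) ≤ 12.

*Proof.* Assume U_0 is connected, and draw it in the plane. We maintain the following invariant.

- The robber is in a connected set U ⊊ U_0, and U_0−U is connected.
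- All neighbours of U in U_0−U lie on at most two disjoint fences A, A′ outside U.
- Each of these is guarded as a fence of some set containing U.

The robber then cannot leave U. Indeed, follow his new region from the old one to its first vertex outside U, and apply Lemma 2(b). Guarding a single vertex establishes the invariant.

If only one of the fences has a neighbour in U, release the other and guard such a neighbour P.

Otherwise consider the connected plane graph induced by U∪A. The U–A edges form a minimal edge cut, so they form a cycle in the dual. The fence A′ lies in a single face. This face is incident with U, and also with A because U_0−U is connected. Hence it lies on the dual cycle. Let e, e′ be the edges of the dual cycle at this face. With the third team of four, guard a fence P of U joining the ends of e and e′ in U.

If e = e′, no vertex of U−P is adjacent to A. If e ≠ e′, then e, e′, P and a subpath of A form a cycle, which the dual cycle crosses exactly at e and e′. This cycle separates A′ from all other U–A edges.

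In each case, every component of U−P is adjacent to at most one of A and A′. So we can release a team and restore the invariant for the robber's component. The set U shrinks at each step, so the robber is captured. ∎

This completes the proof of Theorem B.

For the upper bounds in Theorem C we argue as Quilliot [14] does. Embed a connected non-planar U in a surface of least Euler genus, or of least orientable genus. Fix o ∈ U and fences Q_x from o to each x. The closed walks Q_x + xy + Q_y generate the cycle space, so one of them contains a non-separating cycle. Guarding its two fences costs eight cops and lowers the genus of every remaining component. Induction and Lemma 3 finish the proof.

## 4. Topological tools

From now on, U is connected and embedded in a surface S of Euler genus γ. For X ⊆ U, let rk X be the dimension of the image of the cycle space of X in H_1(S; ℤ_2). We use three standard facts.

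**(T1)** A connected X has Euler genus at most rk X. Indeed, the intersection form of a regular neighbourhood of X factors through this image.

**(T2)** If X and X′ are disjoint, then rk X + rk X′ ≤ γ. Indeed, their images are orthogonal under a nondegenerate form.

**(T3)** A simple n-vertex graph in S has at most 3(n+γ) edges, and at most 2(n+γ) if it is bipartite.

A *site* is a connected set that is the union of at most two fences. Eight cops can guard a site.

Suppose n disjoint sites are given. Suppose further that disjoint connected sets outside these sites are adjacent to k_1, k_2, … of them. Contracting all these sets and applying (T3) gives

Σ_i (k_i − 2) ≤ 2(n+γ).  (1)

Let Y ⊆ U be nonempty, and let X = B(Y,r). For each x ∈ X, fix a *root fence* from a nearest vertex of Y to x, as in Lemma 2(a). It lies in X.

Call Z a *skeleton* of X if Y ⊆ Z ⊆ X, rk Z = rk X, and each component of X contains exactly one component of Z.

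**Lemma 4.**

(a) Suppose Y ⊆ Z_0 ⊆ X and Z_0 has k components. Then Z_0 can be enlarged to a skeleton by adding at most k + rk X − rk Z_0 disjoint sites, each made of subpaths of root fences.

(b) Contracting the components of a skeleton Z makes X planar. In particular, X−Z is planar.

*Proof.* (a) Let Z be the current set. Let Q_x follow the root fence from x to its first vertex in Z. For an edge xy of X, adding the walk Q_x + xy + Q_y to Z adds at most one site and creates no new component. Do this as long as it raises the rank or lowers the number of components.

When the process stops, each such walk has both ends in the same component of Z. Closing it up inside Z gives a homology class already carried by Z. These closed walks and the cycles of Z generate the cycle space of X. Hence Z is a skeleton.

(b) Assume X is connected. Take regular neighbourhoods N_Z ⊂ int N_X, and let Σ be a component of N_X − int N_Z. A closed curve in Σ is disjoint from Z. Since rk Z = rk X, it has zero intersection number with every closed curve in N_X.

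It follows that Σ is a planar surface. It also follows that Σ contains only one boundary circle of N_Z. If it contained two, some closed curve in Σ∪N_Z would cross one of them exactly once. Thus X/Z is a union of planar graphs sharing a single vertex. ∎

**Lemma 5.** Let Z be a skeleton of X. Let 𝓗 be a family of connected subsets of X−Z with at most ν pairwise disjoint members. Then some set of at most 6ν root fences meets every member of 𝓗.

*Proof.* Call a connected subset of X−Z *heavy* if it contains a member of 𝓗. We claim that from any heavy W we can delete at most three root fences so that the number of heavy components left is not exactly one.

Suppose not. Contract Z in the component of X containing W, and extend the resulting simple planar graph to a plane triangulation. (If it has fewer than three vertices, the claim is trivial.) Let Q_x be the root fence from x, stopped at the contracted vertex.

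For an edge xy of the triangulation, let ω(xy) be the winding number modulo 2 of Q_x + xy + Q_y around the unique heavy component of W−Q_x−Q_y.

For a face xyz, choose a vertex in the heavy component of W−Q_x−Q_y−Q_z. It lies in the heavy components for all three pairs. Hence ω(xy)+ω(yz)+ω(zx) is the winding number of the triangle xyz around this vertex. That number is 1 for the outer face and 0 for every other face. But summing over all faces counts each edge twice. This contradiction proves the claim.

Apply the claim recursively to all heavy components. In the resulting forest, the leaves are disjoint heavy sets and every other node has at least two children. So the forest has at most 2ν nodes. ∎

**Lemma 6.** Take Y = {o} and X = U. Let a skeleton Z be partitioned into n sites, and let D ≥ 3. There is a union F of O((n+γ)/D) fences, and a reflexive symmetric relation "linked" on the sites, such that:

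(i) each site not contained in F is linked to at most D² sites;

(ii) two sites joined by a walk in U−F with no inner vertex in Z are linked.

*Proof.* By (1) and Lemma 5, there is a union F_0 of O((n+γ)/D) fences such that each component of U−Z−F_0 is adjacent to fewer than D sites. Link two sites if they are equal, adjacent, or adjacent to a common such component.

By (1), components adjacent to at least three sites give O(D(n+γ)) linked pairs. The other linked pairs of distinct sites are edges of a minor of U, so there are O(n+γ) of them. Add to F_0 the O((n+γ)/D) sites with more than D² links. ∎

Since U−Z is planar, twelve further cops force the robber to touch Z infinitely often, by Lemma 3. We use these twelve cops whenever we apply Lemma 6.

## 5. Sealing off a neighbourhood

From now on γ is large, and

K = ⌊(log γ)^{1/20}⌋,  h = 2^K = γ^{o(1)},  E = γ / log K.

Note that γ/K = O(E).

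**Lemma 7.** Let 1 ≤ |Y| ≤ h, and let s ≥ 1 be an integer. Let 𝒮 be a family of at most K⁷γ disjoint sites in B(Y,s), made of fences of length at most s. Then there is a set Z with rk Z ≥ rk B(Y,s) such that

c(U) ≤ O(E) + max{ c(B(Y,Ks)), c(U − Z − ⋃𝒮) }.

*Proof.* Consider the radii 20^i·s up to Ks. By pigeonhole there is an r with s ≤ r ≤ Ks/20 such that X = B(Y,r) and X⁺ = B(Y,20r) satisfy rk X⁺ − rk X = O(E).

By Lemma 4, X has a skeleton Z consisting of O(γ) sites made of fences of length at most r. (The vertices of Y count as sites.) Extend Z to a skeleton Z⁺ of X⁺ by adding O(E) sites, and guard the added sites permanently.

Put D = ⌈√γ⌉. Consider the connected subsets of X⁺−Z⁺−⋃𝒮 that are adjacent to at least D sites of Z, or to at least D members of 𝒮. Apply (1) to each of these two families of sites. By Lemma 5, a union F of O(K⁷√γ) fences meets all these subsets. Guard F permanently.

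Call the components of X⁺−Z⁺−⋃𝒮−F *cells*. The sites of Z and 𝒮 adjacent to any one cell comprise at most 4D fences.

Assign each fence of these two families to some y ∈ Y within distance r of it. Station 4D reserve teams of four cops at each y. In total we have used O(E) cops.

Whenever the robber is in X⁺ but was not one move earlier, he is in a cell. The reserve teams of each y then return to y and go to guard their assigned fences in the sites adjacent to that cell. These cops are always at vertices within distance 2r+1 of y. So they are ready within (2r+1) + r + (2r+3) moves.

The reserves have at least 19r−1 moves before the robber can touch X, which is enough. While he remains in X⁺, he cannot leave his cell without touching a guarded fence. Therefore, **once the robber has failed to be in X⁺, he can never again safely touch Z or ⋃𝒮.**

After the guards and reserves are placed, the remaining cops play a winning strategy for X⁺. If the robber ever fails to be in X⁺, they switch to one for U−Z−⋃𝒮. ∎

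## 6. Small radius

We first prove a counting lemma, using Clarkson–Shor sampling [5]. Take n disjoint compact connected subsurfaces of S, called *patches*, and let m ≥ 3. A *type* of a simple arc is a set of m patches that is exactly the set met by some subarc. All objects are piecewise linear and in general position.

**Lemma 8.** A finite family of pairwise disjoint simple arcs has O(m³(n+γ)) types in total.

*Proof.* For each type, choose a minimal subarc realising it. Its ends lie in two different patches, which it meets nowhere else.

Mark each patch independently with probability 1/m. Keep a chosen subarc if its two end patches are marked and its other patches are not. Each is kept with probability at least 1/(em²), and the kept subarcs have disjoint interiors. It therefore suffices to show that O(m(n+γ)) are kept.

Put a puncture in every patch, away from the arcs. Extend the kept subarcs inside their end patches to the punctures, keeping their interiors disjoint. By Euler's formula they fall into at most 3(n+γ) homotopy classes. The arcs of one class are linearly ordered, and consecutive ones bound discs with no puncture inside.

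Suppose an unmarked patch meets an arc of a class. Its puncture lies outside these discs. So the patch meets all earlier arcs of the class, or all later ones.

Hence at most 2m unmarked patches meet the class, and membership of each changes at most twice along the order. The class therefore contains at most 4m+1 different types. ∎

**Lemma 9.** If U = B(o,K⁶), then c(U) = O(γ/K).

*Proof.* Take a skeleton of U for Y = {o}. It consists of O(γ) sites made of fences of length at most K⁶. Apply Lemma 6 with D = K, and guard F.

Thicken the vertices of U to discs and its edges to bands. The thickened sites are our patches. For each region contained in U, draw a simple arc in its thickening that visits all its vertex discs, by going around a spanning tree. This arc meets the patch of a site exactly when the region meets the site. Disjoint regions have disjoint arcs.

Let m = K². Repeat the following step as long as possible. Choose a region contained in U that is disjoint from those already chosen and whose arc has at least m³K types not yet seen. Place a cop on it permanently. By Lemma 8, this uses O(γ/K) cops.

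Next, guard a set of sites containing a member of every seen type. To find one, choose each site with probability 1/K, and add one site from each missed type. The expected size is O(γ/K + m³γe^{−m/K}) = O(γ/K).

Every region still safe for the robber now has no seen type and fewer than m³K other types. If an arc meets at least m patches, then each of them belongs to one of its types. So every safe region meets at most m⁴K = K⁹ sites.

Wait until the robber touches a site σ. Follow him for the next 10K⁶ moves, and then until he next touches a site. By Lemma 6, one of the sites he touches at that last moment is joined to σ by a chain of O(K¹⁵) links, through sites with at most K² links each. There are only exp(O(K¹⁵ log K)) = γ^{o(1)} such sites. Cops waiting at o can guard all of them within 10K⁶ moves, and so they capture him. ∎

## 7. Intercepting the robber

**Lemma 10.** Let λ ≥ 1 be an integer, and suppose U = B(o,2K⁶λ). Then there is a set Y with |Y| ≤ h such that

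c(U) ≤ O(E) + c(B(Y,K²λ)).

*Proof.* **Short sites.** Take a skeleton of U rooted at o, as in Lemma 4. Cut each of its sites into layers, each comprising λ consecutive values of d(o,·). Split a layer into its two paths if it is disconnected. This partitions the skeleton into n ≤ 5K⁶γ sites. Each is made of fences of length less than λ and has diameter at most 2λ.

Choose a vertex p_σ in each site σ. If the robber touches σ and τ at times i moves apart, then

d(p_σ, p_τ) ≤ i + 5λ.  (2)

Call σ *dense* if more than n/h of the chosen vertices lie within distance 50λ of p_σ. Among the vertices p_σ with σ dense, let Y be a maximal set with pairwise distances greater than 100λ. Then |Y| ≤ h, and all dense sites lie in B(Y,Kλ).

If there are dense sites, apply Lemma 7 to them with s = Kλ. It remains to show that O(γ/K) cops capture a robber who stays in U and never touches a dense site.

Apply Lemma 6 with D = K⁷, and guard F. We may now assume that the robber touches sites infinitely often. Each site he touches is not dense and has at most K¹⁴ links.

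**Recording the robber's walk.** Put q = 20 and M = 4K⁶, so U has diameter at most Mλ. Divide time into *epochs* of λ moves. An epoch is *active* if the robber touches a site during it.

In each run of inactive epochs, discard all but the first M. Number the remaining epochs 0, 1, 2, …, starting with an active one. Give epoch j a *state* W_j and a *location* as follows.

- If the epoch is active, its state is a site σ touched during it. Its location is p_σ.
- If it is the k-th epoch of an inactive run, its state is (σ,σ′,k). Here σ and σ′ are touched in the active epochs just before and just after the run. Its location is the vertex at distance min{kλ, d(p_σ,p_σ′)} from p_σ on a fixed d-geodesic to p_σ′.

We choose σ to be the first site reached by a path that starts in the following region and runs inside the robber's last region meeting a site. We choose σ′ symmetrically. By Lemma 6(ii), σ and σ′ are linked.

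Let ℱ_j be the list W_0, …, W_j with the entries σ′ erased. The cops know ℱ_j at the end of epoch j. The states have four properties.

*(P1) There are at most N = K^{O(1)}γ states.* This follows from the bound on links.

*(P2) Consecutive locations are within distance qλ.* By (2), the distance is at most 7λ except at the end of an inactive run. If the run has k < M epochs, then d(p_σ,p_σ′) ≤ (k+7)λ. Otherwise its last location is p_σ′. In both cases the distance to the next location is at most 13λ.

*(P3) Given ℱ_{j−2q}, there are at most Δ = K^{O(1)}γ/h possibilities for W_j.* Let σ be the first entry of W_{j−2q}.

Suppose that epoch is active. Then no epoch is discarded between it and epoch j, since M > 2q. By (2), the first entry τ of W_j satisfies d(p_σ,p_τ) ≤ 50λ. This leaves at most n/h choices.

Suppose instead that it is inactive. Then there are at most K¹⁴ choices for its entry σ′. Either τ = σ, or d(p_σ′,p_τ) ≤ 50λ by the same argument.

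In both cases, the other entries of W_j have K^{O(1)} possibilities.

*(P4) A squad of eight cops captures the robber if it knows W_t and reaches its location by the end of epoch t−q.* The squad has at least 19λ moves before epoch t starts.

If W_t = σ, it can guard σ within 7λ moves. If W_t = (σ,σ′,k), put u = max{0, d(p_σ,p_σ′) − kλ}. The squad can guard σ′ within u+7λ moves. By (2), the touch of σ′ that ends the run comes at least u−5λ moves after epoch t starts. So the squad is in time.

**One squad against a random record.** Following Erde [8], a squad guesses a future state and then walks backwards along the robber's predicted route. Put

ν = M⌈log N⌉,  T = (q+1)ν + 3q + M.

Let the *record* (W_0, …, W_T) have any known distribution on the records that can occur. Let e(s,j) be the conditional entropy of W_j given ℱ_s, in natural units. Then

0 ≤ e(s,j) ≤ log N  and  e(j−2q, j) ≤ log Δ.

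For integers t and p with T−ν ≤ t < T and 2q ≤ p ≤ 3q, define the times

s_j = t − p − q(j−t) for t ≤ j < T,  s_T = s_{T−1} − M ≥ 0.

At the end of epoch s_T, the squad samples a guess V_T from the law of W_T given ℱ_{s_T}. For j = T−1, …, t, at the end of epoch s_j it samples V_j from the law of W_j given ℱ_{s_j} and W_{j+1} = V_{j+1}. If that condition has probability zero, it sets V_j = V_{j+1}.

After each guess, the squad walks to the location of the guess. The diameter bound and (P2) give it enough time. By (P4), it captures the robber if V_t = W_t.

Let μ_j be the law of V_j given the record. It depends only on ℱ_{s_j}. Put L_j = 𝔼[−log μ_j(W_j)], so that L_T = e(s_T,T).

Condition on ℱ_{s_j}. The same transition kernel sends μ_{j+1} to μ_j and sends the law of W_{j+1} to that of W_j. Applying a kernel cannot increase Kullback–Leibler divergence. Taking expectations gives

L_j − e(s_j, j) ≤ L_{j+1} − e(s_j, j+1).

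Therefore

L_t ≤ e(s_t, t) + Σ_{j=t+1}^{T} [ e(s_j, j) − e(s_{j−1}, j) ].  (3)

Sum (3) over all ν(q+1) pairs (t,p), and group the terms by their second argument j.

Fix j with T−ν ≤ j < T. As (t,p) runs over the pairs with t < j, the time s_j runs once through an interval of integers ending at j−3q−1. Each such pair contributes e(s_j,j) − e(s_j+q,j). The pairs with t = j contribute e(s,j) for j−3q ≤ s ≤ j−2q. The total telescopes to at most

q log N + e(j−2q, j) ≤ q log N + log Δ.

For j = T, the terms e(s_T,T) − e(s_T+M,T) telescope to at most M log N ≤ ν.

So some pair (t,p) has L_t ≤ (q log N + log Δ + 1)/(q+1). By Jensen's inequality, this squad succeeds with probability at least

π := exp( −(q log N + log Δ + 1)/(q+1) ) ≥ h^{1/21} / (K^{O(1)}γ).

Fixing the squad's random choices gives a deterministic plan that does at least as well. Whether this plan guesses correctly depends only on the record.

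**Many squads against every record.** Choose plans one after another, each against the uniform distribution on the records not yet defeated. Each plan defeats at least a fraction π of those records. There are at most N^{T+1} records, so

O(T log N / π) ≤ γ · K^{O(1)} · 2^{−K/21} = O(γ/K)

squads defeat them all. Here we used log γ = K^{O(1)}. Running all these plans simultaneously captures the robber, whatever he does. ∎

## 8. Proof of Theorem A

Let f(x) be the supremum of c(U) over all string representations and all connected sets U of Euler genus at most x. Section 3 gives f(x) ≤ 8x+12. We prove that, for large integers γ,

f(γ) ≤ f(0.8γ) + O(E).  (4)

Since E = O(γ / log log γ), iterating (4) proves Theorem A.

Embed U in a surface of Euler genus γ. By (T1), we may assume rk U ≥ γ/2. Let t be the least radius for which some ball B(o,t) has rank at least γ/2. Put s = ⌊t/K³⌋.

### Case 1: t ≥ K⁵, and some Y with |Y| ≤ h has rk B(Y,s) ≥ γ/2

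Each edge xx′ of B(Y,s), together with the root fences of x and x′, gives a walk between two vertices y, y′ ∈ Y. This walk lies in B(y,4s). Fix one reference walk for each pair {y,y′} that occurs.

Adding its reference walk to each such walk gives a closed walk in B(y,4s). These closed walks span a subspace of codimension at most h² in the cycle space of B(Y,s). So we can choose at least γ/2 − h² of them that are independent in homology.

Assign each chosen walk to a vertex y whose ball B(y,4s) contains it. Let w(y) be the number assigned to y. Then

rk B(Y′,4s) ≥ w(Y′) for every Y′ ⊆ Y.

Discard all y with w(y) < γ/(20h). The remaining weight is at least 0.4γ.

Now apply ball growing, as in [2], with step b = 10Ks. Pick a remaining y. Take the least i ≥ 0 for which B(y,(i+1)b) has at most twice the remaining weight of B(y,ib). Then i ≤ log₂(20h) ≤ K+5. Set aside the remaining vertices of Y in the smaller ball as one group, discard the others in the larger ball, and repeat.

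The union Y′ of the groups has weight at least 0.2γ. Different groups are more than b apart. So every component of B(Y′,4Ks) lies in a ball of radius (K+5)b + 4Ks < t. By the minimality of t, it has rank less than γ/2.

Apply Lemma 7 to Y′, with radius 4s and 𝒮 empty. By (T1), the first term in the maximum is at most f(γ/2). Since rk Z ≥ 0.2γ, (T1) and (T2) bound the second term by f(0.8γ). This gives (4).

### Case 2: Case 1 does not hold

Put U′ = B(o,Kt). Apply Lemma 7 to {o}, with radius t and 𝒮 empty. By (T1) and (T2),

c(U) ≤ O(E) + max{ c(U′), f(γ/2) }.

Root fences from o to vertices of U′ lie in U′. So U′ is connected and has radius at most Kt in its own metric. Its distances are at least those of U.

If t < K⁵, Lemma 9 gives c(U′) = O(E).

Otherwise put λ = ⌊t/K⁵⌋, so that Kt ≤ 2K⁶λ and K²λ ≤ s. Lemma 10, applied to U′, gives a set Y with |Y| ≤ h and

c(U′) ≤ O(E) + c(B(Y,s)).

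Since Case 1 fails, rk B(Y,s) < γ/2. So the last term is at most f(γ/2).

This proves (4), and with it Theorem A. ∎

## References

1. M. Aigner, M. Fromme, A game of cops and robbers, *Discrete Appl. Math.* 8 (1984).
2. B. Awerbuch, Complexity of network synchronization, *J. ACM* 32 (1985).
3. N. Bowler, J. Erde, F. Lehner, M. Pitz, Bounding the cop number of a graph by its genus, *SIAM J. Discrete Math.* 35 (2021).
4. A. Burgess et al., Cops that surround a robber, *Discrete Appl. Math.* 285 (2020).
5. K. Clarkson, P. Shor, Applications of random sampling in computational geometry II, *Discrete Comput. Geom.* 4 (1989).
6. S. Das, H. Gahlawat, On the cop number of string graphs, *Electron. J. Combin.* 32(4) (2025), P4.8.
7. S. Durocher, M. Kryven, M. Löffler, String graph with cop number 4, *GD 2024*, LIPIcs 320, article 53.
8. J. Erde, A proof of the weak Meyniel conjecture, arXiv:2611.36721.
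9. J. Erde, F. Lehner, Improved bounds on the cop number of a graph drawn on a surface, *Extended Abstracts EuroComb 2021*.
10. T. Gavenčiak, P. Gordinowicz, V. Jelínek, P. Klavík, J. Kratochvíl, Cops and robbers on intersection graphs, *European J. Combin.* 72 (2018); arXiv:1607.08058.
11. F. Lehner, A. Sun, The 2-cops-move cop number of graphs on the torus, Klein bottle, and projective plane, arXiv:2607.21821.
12. B. Mohar, Notes on cops and robber game on graphs, arXiv:1710.11281.
13. B. Mohar, C. Thomassen, *Graphs on Surfaces*, Johns Hopkins University Press, 2001.
14. A. Quilliot, A short note about pursuit games played on a graph with a given genus, *J. Combin. Theory Ser. B* 38 (1985).
15. G. Ringel, *Map Color Theorem*, Springer, 1974.
16. B. Schroeder, The copnumber of a graph is bounded by ⌊(3/2) genus(G)⌋+3, in *Categorical Perspectives*, Birkhäuser, 2001.
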